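\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[A honeycomb law for polyhedral spectral isoperimetry]{A honeycomb law for the Weinstock and P\'olya--Szeg\H{o} problems on convex polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, to leading order as $N\to\infty$, how closely a convex polyhedron in $\R^3$ with at most $N$ faces can approach equality in the isoperimetric inequalities for the first Steklov, Neumann and Dirichlet eigenvalues and for torsional rigidity. In each case the least deficit is an explicit multiple of $\gamma N^{-3/2}$, where $\gamma\approx0.753$ is a sum over the triangular lattice. In every asymptotically optimal sequence, all but $o(N)$ faces are asymptotically congruent regular hexagons. We also obtain the sharp asymptotics of the largest first Steklov eigenvalue at fixed surface area. The main ingredient is a sharp honeycomb inequality for a nonlocal $H^{1/2}$ energy of convex polygons, which plays the role that Fejes T\'oth's moment theorem plays for volume and surface area.
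\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectral isoperimetry on polygons and polyhedra}
For a convex body $K$, let $\sigma_1(K)$ and $\mu_1(K)$ be its first positive Steklov and Neumann eigenvalues, $\lambda_1(K)$ its first Dirichlet eigenvalue, and $T(K)$ its torsional rigidity. Suitably normalized, each of these quantities is extremized by the ball. P\'olya and Szeg\H{o} \cite{PS} asked what replaces the disk among polygons with a given number of sides, and the planar problems have recently been settled in favor of the regular polygon. For $\lambda_1$, Cheng, Gui, Hu and Li \cite{CGHL} treated convex polygons with many sides. Wang \cite{Wang} and Li \cite{Li} proved the general case, and Wang also treated $T$. Luo and Xie \cite{LX} treated $\mu_1$. Cheng and Zhang \cite{CZ} proved the polygonal form of Weinstock's inequality \cite{Weinstock}: the regular $N$-gon maximizes $\sigma_1(P)|\partial P|$. Its relative deficit with respect to the disk is asymptotic to $2\zeta(3)N^{-3}$ \cite{CGHLY,CZ}.

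In three dimensions there is no regular candidate for large $N$, and the first question is which pattern the optimal faces form. For the classical isoperimetric problem the answer goes back to Fejes T\'oth \cite{FT48,FT}. The optimal deficit has order $N^{-1}$, its constant is the second moment of the regular hexagon, and Gruber \cite{Gruber} showed that most optimal faces are nearly regular hexagons. These arguments apply because volume and area are sums of moments of the individual faces. Related hexagonal theorems for energies that are sums over cells appear in \cite{BPT,BFVV}.

Spectral deficits are of a different nature. Near the ball they behave like the squared $H^{1/2}$ norm of the boundary perturbation (see \cite{BDV} for $\lambda_1$ and $T$). This norm couples all the faces. We show that the regular honeycomb minimizes it nevertheless, and we deduce the sharp large-$N$ law for all four problems. To our knowledge, no sharp asymptotic constant was previously known for any of them in three dimensions.

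\subsection{Main results}
Let $B\subset\R^3$ be the unit ball and $\PP_N$ the class of convex polyhedra with at most $N$ faces. In dimension $n$, the functional of \cite{CZ} extends to $\sigma_1|\partial K||K|^{(2-n)/n}$, the normalization singled out in \cite{KM}. For $n=3$ we write
\[
J(K)=\sigma_1(K)\,|\partial K|\,|K|^{-1/3}.
\]
The ball maximizes $J$ among convex bodies by the work of Bucur, Ferone, Nitsch and Trombetti \cite{BFNT}. Define four scale-invariant deficits by setting, when $|K|=|B|$,
\[
\delta_\sigma=1-\frac{J(K)}{J(B)},\qquad
\delta_\mu=1-\frac{\mu_1(K)}{\mu_1(B)},\qquad
\delta_\lambda=\frac{\lambda_1(K)}{\lambda_1(B)}-1,\qquad
\delta_T=1-\frac{T(K)}{T(B)}.
\]
The constant that takes the place of $2\zeta(3)$ is $\gamma=(2\pi/\sqrt3)^{3/2}\,\ee$, where
\begin{equation}\label{eq:e}
\ee=\frac{\zeta(3)}{3\pi^3}+\frac{9\sqrt3}{4\pi^5}\,Z,\qquad
Z=24\sum_{\substack{d\ge1\\ 3\nmid d}}\ \sum_{\substack{j\in\mathbb Z\\ j\equiv d\ (2)}}\frac1{d^2(d^2+3j^2)^{3/2}}.
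\end{equation}
Numerically, $\ee\approx0.109$ and $\gamma\approx0.753$.

\begin{thm}[Sharp polyhedral deficits]\label{thm:main}
Put $c_\sigma=1$, $c_\mu=2/(\mu_1(B)-2)$, $c_\lambda=2$ and $c_T=5$. For each $\bullet\in\{\sigma,\mu,\lambda,T\}$,
\[
\inf_{P\in\PP_N}\delta_\bullet(P)=\bigl(c_\bullet\gamma+o(1)\bigr)N^{-3/2}\qquad(N\to\infty).
\]
One sequence of polyhedra attains all four asymptotic values.
\end{thm}

\begin{thm}[Crystallization of the faces]\label{thm:faces}
Fix $\bullet\in\{\sigma,\mu,\lambda,T\}$. Let $P_N\in\PP_N$ satisfy $|P_N|=|B|$ and $\delta_\bullet(P_N)\le(c_\bullet\gamma+o(1))N^{-3/2}$. Then $P_N$ has $N-o(N)$ faces. For every $\eta>0$, all but $o(N)$ of them are hexagons which, after dilation by $(\sqrt3N/2\pi)^{1/2}$, lie within Hausdorff distance $\eta$ of a regular hexagon of inradius $1$.
\end{thm}

If only the surface area is fixed, the isoperimetric ratio contributes a larger term.

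\begin{cor}[The polyhedral Weinstock problem at fixed area]\label{cor:area}
As $N\to\infty$,
\[
1-\frac{5\pi+o(1)}{18\sqrt3\,N}\ \le\ \sup_{P\in\PP_N}\sigma_1(P)\sqrt{\frac{|\partial P|}{4\pi}}\ \le\ 1-\frac{5\pi}{18\sqrt3\,N}-\frac{\gamma-o(1)}{N^{3/2}}.
\]
\end{cor}

These results rest on a planar inequality that holds for every $N$. For a convex polygon $K$, let $\omega_j$ and $e_j$ be its Neumann eigenvalues and orthonormal eigenfunctions, and put
\[
[\psi]_K^2=\inf\Bigl\{\int_{K\times(0,\infty)}|\nabla U|^2:\ U(\cdot,0)=\psi\Bigr\}=\sum_j\sqrt{\omega_j}\,\langle\psi,e_j\rangle^2 .
\]

\begin{thm}[Nonlocal honeycomb inequality]\label{thm:honey}
Let $\{K_i\}$ be a family of at most $N$ convex polygons with at most $6N$ sides in total, and let $c_i\in\R^2$ be arbitrary. Then
\begin{equation}\label{eq:honey}
\sum_i\bigl[\tfrac12|x-c_i|^2\bigr]_{K_i}^2\ \ge\ \ee\,(2\sqrt3N)^{-3/2}\Bigl(\sum_i|K_i|\Bigr)^{5/2},
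\end{equation}
with equality exactly for $N$ congruent regular hexagons centered at the points $c_i$.

Suppose that $N\to\infty$, that $\sum_i|K_i|=2\sqrt3N$, and that the ratio of the two sides tends to $1$. Then the family has $N-o(N)$ members. For every $\eta>0$, all but $o(N)$ of them are hexagons within Hausdorff distance $\eta$ of a regular hexagon of inradius $1$.
\end{thm}

Unlike the planar results quoted above, Theorems~\ref{thm:main} and~\ref{thm:faces} are asymptotic and assume convexity. We do not identify the optimal polyhedron for any fixed $N$.

\subsection{Analytic and geometric mechanisms of the proof}
The proof has three parts.

\smallskip\noindent\emph{1. Transplanting the hexagonal flux.}
We cut each polygon into triangles and bound the energy above each triangle from below, using an affine image of the exact flux field of the honeycomb. No matching between adjacent triangles is required. The bound involves only two moments of the reference field, which we estimate by Fourier series and a Rellich identity. The result is an inequality that is affine in the apex angle and can therefore be summed. The division into triangles and the counting follow Fejes T\'oth \cite{FT}, and affine transplantation goes back to \cite{PS}. The relaxation to Neumann prisms is a three-dimensional version of a half-strip argument in \cite{CZ}.

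\smallskip\noindent\emph{2. From deficits to the face energy.}
On each face of a polyhedron, $|x|^2/2$ is exactly a function of the type in \eqref{eq:honey}. For $\sigma_1$ and $\mu_1$ we correct the classical radial trial field by a tangential field, as \cite{CZ} does in the plane, and the gain is the $H^{1/2}$ energy of the radial function. For $\lambda_1$ and $T$ we separate this energy from the low-frequency part of the second variation. Only Lipschitz closeness to the ball is used.

\smallskip\noindent\emph{3. Hexagonal competitors.}
We circumscribe polyhedra about the ball along patches of triangular lattice. Octahedral symmetry prevents the triple Steklov and Neumann eigenvalues from splitting.

\subsection{Organization of the paper and conventions}
Section~\ref{sec:honey} proves Theorem~\ref{thm:honey}. Section~\ref{sec:lower} bounds the deficits from below, Section~\ref{sec:upper} constructs the competitors, and Section~\ref{sec:final} completes the proofs.

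For $f$ on $\Sp$, let $f_\ell$ be its component of degree $\ell$ in spherical harmonics, and let $\|f\|$ be its $L^2$ norm. We write $\D(f)=\sum_\ell\ell\|f_\ell\|^2$ for the Dirichlet energy of its harmonic extension to $B$. Decimals in inequalities are exact, and all numerical checks are finite hand computations.

\section{The nonlocal honeycomb inequality}\label{sec:honey}

\subsection{The hexagonal reference field and its moments}
Let $\Gamma$ be the triangular lattice with minimal distance $2$. Orient it so that
\[
\Delta_0=\{(x,y):0\le x\le1,\ |y|\le x/\sqrt3\}
\]
is one of the six equilateral triangles forming the Voronoi hexagon of the origin. Its side is $\rho=2/\sqrt3$ and its area is $\rho/2$.

Let $\phi_0=\frac12\dist(\cdot,\Gamma)^2$, let $u_0$ be its bounded harmonic extension to $\{z>0\}$, and put $g_0=-\partial_zu_0(\cdot,0)\in L^2_{\rm loc}$. The $x$-axis and the lines containing the sides of $\Delta_0$ are axes of symmetry of $\phi_0$. Hence $u_0$ has zero normal derivative on the walls of $\Pi_0=\Delta_0\times(0,\infty)$, the function $g_0$ has mean zero on $\Delta_0$, and
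\begin{equation}\label{eq:flux}
\int_{\Delta_0}g_0\,U(\cdot,0)=\int_{\Pi_0}\nabla u_0\cdot\nabla U
\end{equation}
for every $U$ of finite energy. Define
\[
E_0=\int_{\Pi_0}|\nabla u_0|^2,\qquad m=\frac1{2E_0}\int_{\Delta_0}g_0\,y^2,\qquad n=\frac2{E_0}\int_{\Pi_0}(\partial_yu_0)^2 .
\]
By \eqref{eq:flux}, Fourier expansion and symmetry,
\begin{equation}\label{eq:moments}
\frac12\int_{\Delta_0}g_0\,x^2=(1-m)E_0,\qquad \int_{\Pi_0}(\partial_xu_0)^2=\frac{1-n}2E_0,\qquad \int_{\Pi_0}(\partial_zu_0)^2=\frac{E_0}2 .
\end{equation}
In particular $0\le n\le1$.

\begin{lem}[Moments of the reference field]\label{lem:moments}
One has $E_0=\ee|\Delta_0|$, $\int_{\Delta_0}g_0\,x\ge0$, and
\[
0.115<m<\tfrac3{16},\qquad n-4m<-0.27 .
\]
\end{lem}

\begin{proof}
\emph{Fourier coefficients.} Let $v_1,v_2,v_3$ be three vertices of the Voronoi hexagon with sum zero. The dual lattice consists of the vectors $k$ with $k\cdot v_j=2\pi d_j/3$, where the $d_j$ are integers with sum zero that are congruent modulo $3$. Moreover $|k|^2=\frac{4\pi^2}3Q$, where $Q=\frac16\sum d_j^2$.

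Modulo $\Gamma$, the edges of the tiling are the segments $[v_j,2v_j]$. They have length $1$ per unit area, and $-\Delta\phi_0=2(\mathcal H^1|_{\rm edges}-1)$. Thus for $k\ne0$,
\[
\widehat\phi_0(k)=\frac{2a_k}{|k|^2},\qquad a_k=a_{-k}=\frac13\sum_j\int_1^2\cos(t\,k\cdot v_j)\,dt .
\]
Call $k$ of the \emph{first kind} if $3\nmid d_j$, and of the \emph{second kind} if some $d_j$ vanishes. Then:
\begin{itemize}
\item if $d_j\equiv1\pmod 3$, then $a_k=-\frac{\sqrt3}{2\pi}S$, where $S=\sum_j d_j^{-1}$;
\item if $k$ is of the second kind, then $a_k=\frac13$, and there are six such vectors of each length $2\pi,4\pi,\dots$;
\item otherwise $a_k=0$.
\end{itemize}
The energy per unit area is $\sum_kw_k$, where $w_k=4a_k^2|k|^{-3}$. The second kind contributes $\zeta(3)/(3\pi^3)$. The first kind contributes $\frac{9\sqrt3}{4\pi^5}\sum S^2Q^{-3/2}$, summed over the triples with $d_j\equiv1$. Since $\sum d_j=0$, we have $S^2=\sum d_j^{-2}$. Writing $|d_1|=d$ and $d_2-d_3=3j$ gives $Q=(d^2+3j^2)/4$, so the last sum equals $Z$. This proves $E_0=\ee|\Delta_0|$.

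\emph{An upper bound for $\ee$.} Let $s(d)=\sum_{j\equiv d\,(2)}(d^2+3j^2)^{-3/2}$. Keep the terms with $|j|\le5$. By the midpoint rule for $(3j^2)^{-3/2}$, the remaining terms sum to at most $1/(216\sqrt3)$ for odd $d$ and $1/(150\sqrt3)$ for even $d$. This gives
\[
s(1)<0.2692,\qquad s(2)<0.1655,\qquad s(4)<0.0369,\qquad s(5)<0.0236 .
\]
Comparison with an integral gives $s(d)\le d^{-3}+d^{-2}/\sqrt3$, so $\sum_{d\ge7}s(d)d^{-2}<0.000875$. Therefore
\begin{equation}\label{eq:ebound}
Z<7.553,\qquad \ee<0.1092 .
\end{equation}

\emph{The moments of $g_0$.} Let $\psi$ be the periodic function with mean zero and $\widehat\psi(k)=2a_k|k|^{-3}$. Then $g_0=-\Delta\psi$. The function $\psi$ has the symmetries of $\phi_0$, so it has mean zero on $\Delta_0$ and zero normal derivative on $\partial\Delta_0$. Green's formula gives
\[
\int_{\Delta_0}g_0\,x=\rho\int_1^2\psi(tv_1)\,dt-\rho\int_0^1\psi(tv_1)\,dt,\qquad
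\frac12\int_{\Delta_0}g_0\,y^2=\rho\int_0^1t\,\psi(tv_1)\,dt .
\]
In these integrals we may average over $v_1,v_2,v_3$. The average of $\int_0^1\cos(t\,k\cdot v_j)\,dt$ is $-a_k/2$ for the first kind and $a_k$ for the second. Hence every term in the series for $\int g_0x$ is nonnegative.

The average of $\int_0^1t\cos(t\,k\cdot v_j)\,dt$ is $m_ka_k$, where
\[
m_k=-\frac12+\frac{3\sqrt3}{4\pi}S\quad\text{(first kind)},\qquad m_k=\frac12\quad\text{(second kind)}.
\]
Hence $m\ee=\sum_kw_km_k$. The main contributions to $Z$ are the following, each triple being counted with its permutations.
\[
\begin{array}{lcccc}
\toprule
\text{triple}&(1,1,-2)&(4,-2,-2)&(1,4,-5)&(1,7,-8)\\
\midrule
S&3/2&-3/4&21/20&57/56\\
\text{contribution to }Z&6.75&0.2109\ldots&0.3571\ldots&0.0750\ldots\\
\text{lower bound for }m_k&0.1202&-0.8102&-0.0659&-0.0792\\
\bottomrule
\end{array}
\]
By \eqref{eq:ebound}, the other triples contribute less than $0.16$ to $Z$. A triple with $S<0$ has two negative entries $-a,-b$ with $a,b\in\{2,5,8,\dots\}$. So the other triples satisfy $S\ge-\frac12-\frac15+\frac17$ and $m_k>-0.731$. It follows that
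\[
m\ee>\frac{\zeta(3)}{6\pi^3}+\frac{9\sqrt3}{4\pi^5}\cdot0.493>0.0127,
\]
and thus $m>0.115$. In the other direction, $S\le\frac32$ gives $m_k<0.121$ for the first kind. The second kind carries less than $0.131$ of the total weight, because $Z>6.75$. Hence $m<0.171<\frac3{16}$.

\emph{A Rellich identity.} With $V=(0,y,0)$,
\[
\operatorname{div}\bigl(|\nabla u_0|^2V-2(V\cdot\nabla u_0)\nabla u_0\bigr)=|\nabla u_0|^2-2(\partial_yu_0)^2 .
\]
Integrate over $\Delta_0\times(z_0,\infty)$ and let $z_0\downarrow0$. Since $\nabla u_0(\cdot,z_0)$ converges in $L^2(\Delta_0)$ and $\partial_y\phi_0=y$ there, we obtain
\[
(1-n)E_0=\frac{\sqrt3}2\int_0^\infty\!\!\int_0^\rho|\nabla u_0|^2\,s\,ds\,dz-4mE_0 .
\]
The integral is taken over one slanted wall, with $s$ the distance from the $z$-axis. On this wall $u_0(s,0)=s^2/2$.

Let $j_1<j_2<\cdots$ be the positive zeros of $J_1$. Expand in the functions $J_0(j_is/\rho)$, normalized in $L^2((0,\rho),s\,ds)$. The squared coefficients of $s^2/2$ are $2\rho^6j_i^{-4}$, and the least energy of the $i$-th mode is $j_i/\rho$ times its squared coefficient. So the double integral is at least $2\rho^5\sum j_i^{-3}$. The classical bounds $j_1<3.832$, $j_2<7.016$ and $j_i<(i+\frac14)\pi$ give $\sum j_i^{-3}>0.0226$. Since $E_0=\ee/\sqrt3$,
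\[
1-n+4m\ge\frac{3\rho^5\cdot0.0226}{0.1092}>1.27 .\qedhere
\]
\end{proof}

\subsection{An inequality for a single triangle}
Let $\Delta$ be a triangle with a distinguished vertex $o$, and let $a$ be its angle at $o$. Write $\Delta=o+L\Delta_0$ with $L$ linear, let $p$ and $q$ be the columns of $L$, and put $\alpha=|\det L|=|\Delta|/|\Delta_0|$. For $t\in[0,1]$ set $M_t=(1-t)|p|^2+t|q|^2$. Define the scale-invariant quantity
\[
\G(\Delta)=\alpha\,M_n^{1/3}M_m^{-4/3}.
\]

\begin{lem}[Flux transplantation]\label{lem:flux}
If $(o-c)\cdot(X-o)\ge0$ for all $X\in\Delta$, then
\[
\bigl[\tfrac12|X-c|^2\bigr]_\Delta^2\ge E_0\,\alpha^{5/2}\,\G(\Delta)^{-3/2}.
\]
\end{lem}

\begin{proof}
Let $U$ be an extension of $\frac12|X-c|^2$. For $t>0$, put $\widetilde U(x,y,z)=U(o+xp+yq,tz)$. Since $g_0$ has mean zero and is even in $y$,
\[
\int_{\Delta_0}g_0\,\widetilde U(\cdot,0)=(o-c)\cdot p\int_{\Delta_0}g_0\,x+E_0M_m\ge E_0M_m .
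\]
Here we used Lemma~\ref{lem:moments} and the fact that $o+p\in\Delta$. By \eqref{eq:flux}, the left side is the integral over $\Pi_0$ of the scalar product of $\nabla U$ with $(p\,\partial_xu_0+q\,\partial_yu_0,\ t\,\partial_zu_0)$. By symmetry $\int_{\Pi_0}\partial_xu_0\,\partial_yu_0=0$. So \eqref{eq:moments} and Cauchy--Schwarz give
\[
E_0^2M_m^2\le\frac{E_0}2(M_n+t^2)\cdot\frac1{t\alpha}\int_{\Delta\times(0,\infty)}|\nabla U|^2 .
\]
Take $t=M_n^{1/2}$.
\end{proof}

\begin{lem}[Affine bound in the apex angle]\label{lem:angle}
There is $\beta\in(0,3/\pi)$ such that every triangle satisfies
\[
\G(\Delta)\le1+\beta(a-\pi/3),
\]
with equality only if $\Delta$ is equilateral.
\end{lem}

\begin{proof}
\emph{Isosceles triangles.} Suppose $p\perp q$, and put $c=\cos a$ and $\xi=\frac12-c\in(-\frac12,\frac32)$. After scaling, $|p|^2=1-\frac23\xi$ and $|q|^2=1+2\xi$. Hence
\[
\G=\frac2{\sqrt3}\sin a\;e^{h(\xi)},\qquad h(\xi)=\tfrac13\log(1-A'\xi)-\tfrac43\log(1-A\xi),
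\]
where $A=\frac23(1-4m)$ and $A'=\frac23(1-4n)$. Put $\kappa_*=0.43$. Lemma~\ref{lem:moments} gives
\[
0<A<0.36,\qquad \kappa:=h'(0)=\tfrac29(3+4n-16m)\in(0,\kappa_*).
\]
Define $\beta(s)=\frac1{\sqrt3}+\frac{\sqrt3}2s$ and $\beta=\beta(\kappa)$. Then $0<\beta<\beta(\kappa_*)<0.95<3/\pi$.

For $\xi\ge-\frac12$ we have $\frac{\sqrt3}2(A^{-1}-\xi)\ge\kappa_*^{-1}-\xi$. Therefore
\[
h''\le\frac{4A^2}{3(1-A\xi)^2}\le\frac{\kappa_*^2}{(1-\kappa_*\xi)^2}=r'',\qquad\text{where } r(\xi)=-\log(1-\kappa_*\xi)-\kappa_*\xi .
\]
Thus $h\le\kappa\xi+r$. With $t=\kappa/\kappa_*$, this gives
\[
\G\le F_1^tF_0^{1-t}\le tF_1+(1-t)F_0,\qquad F_1=\frac{2}{\sqrt3}\,\frac{\sin a}{1-\kappa_*\xi},\quad F_0=\frac2{\sqrt3}\sin a\;e^{r(\xi)} .
\]
At $a=\pi/3$ both functions equal $1$, and their slopes in $a$ are $\beta(\kappa_*)$ and $\beta(0)$ respectively. It suffices to show that each lies strictly below its tangent line at all other $a\in(0,\pi)$.

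Write $1-\kappa_*\xi=b+\kappa_*c$ with $b=0.785$. The sign of $F_1''$ is that of $2\kappa_*^2-b^2+b\kappa_*c$. So $F_1$ is convex on $[0,a_1]$ and strictly concave on $[a_1,\pi]$, for some $a_1<\pi/3$. It lies strictly below the tangent at $a_1$, and also at $0$ because $\beta(\kappa_*)<3/\pi$. This proves the claim for $F_1$.

For $F_0$ we use $(r')^2=\kappa_*^2\xi^2r''$, $c\xi\le\frac1{16}$ and $(1-c^2)(b+\kappa_*c)^{-2}\le(b^2-\kappa_*^2)^{-1}$. They give
\[
\frac{F_0''}{F_0}=-1+3c\,r'+(1-c^2)\bigl(r''+(r')^2\bigr)
\le-1+\frac{3\kappa_*^2}{16b}+\frac{\kappa_*^2(1+\frac94\kappa_*^2)}{b^2-\kappa_*^2}<-0.3 .
\]
So $F_0$ is strictly concave.

\emph{General triangles.} Fix $|p|$ and $|q|$, and let $s\in(0,1]$ be the sine of the angle between $p$ and $q$. Then $\G$ is proportional to $s$, and
\[
\cot a=\frac{3|p|^2-|q|^2}{2\sqrt3\,|p||q|\,s}.
\]
If $|q|^2<3|p|^2$, then $1+\beta(a-\pi/3)-\G$ is concave in $s$. It is positive at $s=0$ and nonnegative at $s=1$, hence positive for $s<1$. If $|q|^2\ge3|p|^2$, decreasing $s$ strictly decreases $\G$ and does not decrease $a$.
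\end{proof}

\subsection{Summation over the triangles}

\begin{proof}[Proof of Theorem~\ref{thm:honey}]
Both sides of \eqref{eq:honey} are homogeneous of degree $5$ under dilation, so we assume $\sum|K_i|=2\sqrt3N$. The right side is then $6NE_0$.

Let $o_i$ be the point of $K_i$ nearest to $c_i$. Join it to the vertices of $K_i$ and discard degenerate triangles. This produces $M\le6N$ triangles $\Delta_j$, each satisfying the hypothesis of Lemma~\ref{lem:flux}, with $\sum\alpha_j=6N$. The apex angles in $K_i$ sum to $2\pi$ if $c_i$ is interior, and to at most $\pi$ otherwise. Put
\[
L_j=1+\beta(a_j-\pi/3)\ge1-\beta\pi/3>0,\qquad x_j=\alpha_j/L_j,\qquad \theta_j=\G(\Delta_j)/L_j\le1 .
\]
Let $\E$ denote the left side of \eqref{eq:honey}. Restricting extensions to the prisms over the triangles gives $\E\ge E_0\sum L_jx_j^{5/2}\theta_j^{-3/2}$. Since $\sum L_jx_j=6N$,
\begin{equation}\label{eq:sum}
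\begin{aligned}
\frac{\E}{E_0}-6N\ \ge\ &\sum_jL_j\Bigl(x_j^{5/2}\theta_j^{-3/2}-\frac52x_j+\frac32\Bigr)\\
&+\frac32\Bigl(1-\frac{\beta\pi}3\Bigr)(6N-M)+\frac{3\beta}2\Bigl(2\pi N-\sum_ja_j\Bigr).
\end{aligned}
\end{equation}
Every term on the right is nonnegative, which proves \eqref{eq:honey}. Equality forces $N$ polygons with interior points $c_i$, each made of equilateral triangles with $\alpha_j=1$. Conversely, on a regular hexagon of inradius $1$ the optimal extension is $u_0$, so equality holds in that case.

Now suppose the left side of \eqref{eq:sum} is $o(N)$. The last term shows that $N-o(N)$ polygons contain $c_i$ in their interior. The bracket in the first sum is bounded away from zero outside any neighborhood of $(x,\theta)=(1,1)$. Also $\G\to0$ as a triangle degenerates, so by Lemma~\ref{lem:angle}, $\theta_j$ is near $1$ only if $\Delta_j$ is nearly equilateral. Hence, for any fixed tolerance, all but $o(N)$ triangles are within that tolerance of a congruent copy of $\Delta_0$. A polygon with interior $c_i$ and no exceptional triangle has exactly six triangles and is close to a regular hexagon of inradius $1$.
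\end{proof}

\section{Nearly spherical polyhedra: lower bounds for the deficits}\label{sec:lower}

\subsection{The face energy}
Let $P=P_N$ be convex polyhedra with $|P|=|B|$ that converge to $B$ in Hausdorff distance. Write
\[
\partial P=\{R(\theta)\theta:\theta\in\Sp\},\qquad \varphi=R-1,\qquad \eps^2=\D(\varphi)>0 .
\]
By convexity, $\|\varphi\|_\infty+\|\nabla\varphi\|_\infty\to0$, and the largest diameter of a face tends to $0$. The map $\Phi(x)=R(x/|x|)x$ sends $B$ onto $P$, and $D\Phi\to I$ uniformly. We identify functions on $P$ and on $B$ through $\Phi$. This changes Dirichlet energies and interior or boundary $L^2$ norms by factors $1+o(1)$.

The volume constraint $\int(\varphi+\varphi^2+\varphi^3/3)=0$ and the inequality $\|\varphi-\varphi_0\|^2\le\D(\varphi)$ give
\begin{equation}\label{eq:vol}
\int_{\Sp}\varphi=-(1+o(1))\|\varphi\|^2,\qquad \|\varphi\|\le(1+o(1))\eps .
\end{equation}
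Composing a harmonic extension with a Lipschitz function shows that, for $G$ of class $C^1$ near $1$,
\begin{equation}\label{eq:chain}
\D\bigl(G(R)-G'(1)\varphi\bigr)=o(\eps^2).
\end{equation}

Define the \emph{face energy} by
\[
\E(P)=\sum_K\bigl[\tfrac12|x|^2\bigr]_K^2,
\]
where the sum runs over the faces of $P$. On the plane of $K$, the function $|x|^2$ differs by a constant from $|x-c_K|^2$, where $c_K$ is the projection of the origin. By Euler's formula the faces of $P\in\PP_N$ have fewer than $6N$ sides in total. Since $|\partial P|\to4\pi$, Theorem~\ref{thm:honey} gives
\begin{equation}\label{eq:Elower}
\E(P)\ge(4\pi\gamma-o(1))N^{-3/2}\qquad(P\in\PP_N).
\end{equation}

\begin{lem}[The face energy sees only high frequencies]\label{lem:high}
One has $\E(P)\le(1+o(1))\eps^2$. More precisely, if $\varphi/\eps\rightharpoonup\varphi_\infty$ in $H^{1/2}(\Sp)$, then
\[
\E(P)\le\bigl(1-\D(\varphi_\infty)+o(1)\bigr)\eps^2 .
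\]
\end{lem}

\begin{proof}
By the Payne--Weinberger inequality \cite{PW}, the positive Neumann eigenvalues of a face satisfy $\sqrt\omega\ge\pi/\diam K$, which tends to infinity uniformly.

Let $f\in H^{1/2}(\Sp)$ have harmonic extension $h$, and put $U(x,z)=h(e^{-z}x/|x|)$ for $x\in\partial P$. Then
\[
\D(f)=(1+o(1))\sum_K\int_{K\times(0,\infty)}|\nabla U|^2e^{-z}.
\]
The minimum of $\int_0^\infty(b'^2+\omega b^2)e^{-z}dz$ with $b(0)=1$ is $\sqrt{\omega+1/4}-1/2\ge\sqrt\omega-1/2$. Expanding in Neumann eigenfunctions on each face gives $\sum_K[f]_K^2\le(1+o(1))\D(f)$, uniformly in $f$. Taking $f=R^2/2$ and using \eqref{eq:chain} proves the first claim.

For a fixed smooth $\psi$ we have $[\psi]_K^2\le\pi^{-1}\diam K\int_K|\nabla\psi|^2$, so $\sum_K[\psi]^2_K\to0$. Applying the preceding bound to $R^2/(2\eps)-\psi$ gives
\[
\limsup\E(P)/\eps^2\le1-2\D(\varphi_\infty,\psi)+\D(\psi).
\]
Now let $\psi\to\varphi_\infty$.
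\end{proof}

The rest of this section proves the following.

\begin{prop}[Deficits dominate the face energy]\label{prop:lower}
Let $P=P_N$ be convex polyhedra with $|P|=|B|$ and $\delta_\bullet(P)\to0$. After suitable translations, $P\to B$ and
\[
\delta_\bullet(P)\ge(c_\bullet-o(1))\,\frac{\E(P)}{4\pi}.
\]
\end{prop}

\subsection{The Steklov and Neumann eigenvalues}\label{sec:SN}
We treat both problems together. Let $\Lambda$ be the first positive eigenvalue of $P$ and $\Lambda_0$ that of $B$. Let $U(x)=g(|x|)x/|x|$, with the following choices.
\begin{itemize}
\item \emph{Steklov case:} $\langle\cdot,\cdot\rangle$ is the product of $L^2(\partial P)$, and $g(r)=r$.
\item \emph{Neumann case:} $\langle\cdot,\cdot\rangle$ is the product of $L^2(P)$. On $[0,1]$, $g$ is the positive radial profile of the first eigenfunctions of $B$, and $g=g(1)$ beyond.
\end{itemize}
Translate $P$ so that $U$ has mean zero for this product. The origin then lies in $P$. Put $\widetilde\Lambda=\int_P|\nabla U|^2/\langle U,U\rangle\ge\Lambda$, and let $\widetilde\delta\le\delta_\bullet$ be the deficit with $\Lambda$ replaced by $\widetilde\Lambda$.

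We use two known facts about convex bodies with $|P|=|B|$. In the Steklov case, $\int_{\partial P}|x|^2\ge|\partial P|$ \cite{BFNT}. In the Neumann case, $\widetilde\Lambda\le\Lambda_0$ \cite{Weinberger}. In both, equality holds only for the ball centered at the origin. Each says that $\widetilde\delta\ge0$.

The diameters of the $P$ are bounded. In the Neumann case this follows from the standard bound $\mu_1\le C/\diam^2P$. In the Steklov case, choose $p\in P$ with $|p|\ge\frac12\diam P$. Every line meeting $p+\frac18(P-p)$ meets $\partial P$ at distance at least $\frac38\diam P$ from the origin. Crofton's formula then gives $\int_{\partial P}|x|^2\ge c|\partial P|\diam^2P$, whereas $1-\widetilde\delta=|\partial P|/\int_{\partial P}|x|^2$. Blaschke selection and the equality cases now give $P\to B$.

The limit of $\langle U,U\rangle$ is $4\pi$ in the Steklov case. In the Neumann case it is $2\pi g(1)^2(\Lambda_0-2)/\Lambda_0$, by Lommel's integral and $g'(1)=0$. In both cases, therefore,
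\begin{equation}\label{eq:convert}
\delta_\bullet=\widetilde\delta+(c_\bullet+o(1))\,\frac{(\widetilde\Lambda-\Lambda)\langle U,U\rangle}{4\pi g(1)^2}.
\end{equation}

Let $G(r)=\int_1^rg$ and $f=G(R)$. Since $\nu\,dS=(R^2\theta-R\nabla R)\,d\theta$ on $\partial P$,
\begin{equation}\label{eq:normal}
\partial_\nu U\,dS=\bigl(g'(R)R^2\theta-\nabla f\bigr)\,d\theta .
\end{equation}
Define on $B$ the tangential field
\[
W(r\theta)=\sum_{\ell\ge1}\frac{r^\ell}{\ell+1}\nabla f_\ell(\theta).
\]
By Bochner's formula, the components of $\nabla f_\ell$ have total Dirichlet energy $\ell^2(\ell+1)^2\|f_\ell\|^2$ on $\Sp$. Different degrees are orthogonal. Hence
\[
\int_B|\nabla W|^2=\sum_\ell\frac{\ell^2}{\ell+1}\|f_\ell\|^2\le\D(f),\qquad \int_{\Sp}\nabla f\cdot W=\D(f).
\]
Transplant $W$ to $P$ by $\Phi$. It remains pointwise orthogonal to the radial fields $U$ and $\Delta U$. So the variance of $U+W$ is at least $\langle U,U\rangle$, and Green's formula with \eqref{eq:normal} gives $\int_P\nabla U\cdot\nabla W=-\D(f)$. Testing with the components of $U+W$ yields
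\[
\Lambda\langle U,U\rangle\le\int_P|\nabla U|^2-(1-o(1))\D(f).
\]
By \eqref{eq:chain}, $(\widetilde\Lambda-\Lambda)\langle U,U\rangle\ge(1-o(1))g(1)^2\eps^2$. Together with \eqref{eq:convert} and Lemma~\ref{lem:high}, this proves Proposition~\ref{prop:lower} for $\sigma$ and $\mu$.

\subsection{Torsional rigidity and the Dirichlet eigenvalue}\label{sec:DT}
Place the barycenter of $P$ at the origin. If the diameters were unbounded, the inradii would tend to $0$ along a subsequence, forcing $T\to0$ and $\lambda_1\to\infty$. So $P\to B$, by Blaschke selection, continuity on convex bodies, and the equality cases of the Saint-Venant and Faber--Krahn inequalities.

It suffices to argue along subsequences, and by \eqref{eq:vol} we may assume $\varphi/\eps\rightharpoonup\varphi_\infty$ in $H^{1/2}$. The volume and barycenter conditions show that $\varphi_\infty$ has no components of degree $0$ or $1$. We will prove
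\begin{equation}\label{eq:split}
\delta_\bullet\ge\frac{c_\bullet\eps^2}{4\pi}\bigl(1-\D(\varphi_\infty)+q(\varphi_\infty)-o(1)\bigr),
\end{equation}
where $q(\varphi_\infty)\ge0$, with strict inequality unless $\varphi_\infty=0$. Since $\D(\varphi_\infty)\le1$, the number $1-\D(\varphi_\infty)+q(\varphi_\infty)$ is positive. Lemma~\ref{lem:high} then gives the proposition.

\smallskip\noindent\emph{Torsion.}
Let $H$ be harmonic in $P$ with boundary values $|x|^2/2$. The torsion function is $(H-|x|^2/2)/3$, so $9T(P)=\int_P|x|^2-\int_P|\nabla H|^2$. By \eqref{eq:vol} and \eqref{eq:chain},
\begin{equation}\label{eq:torsion}
9\bigl(T(B)-T(P)\bigr)=\eps^2-\|\varphi\|^2+o(\eps^2).
\end{equation}
Since $T(B)=4\pi/45$, this is \eqref{eq:split} with $q(\varphi_\infty)=\sum_{\ell\ge2}(\ell-1)\|\varphi_{\infty,\ell}\|^2$.

\smallskip\noindent\emph{The Dirichlet eigenvalue.}
Let $v=\sin(\pi r)/(\pi r)$, so that $v(1)=0$, $v'(1)=-1$, $v''(1)=2$ and $\int_Bv^2=2/\pi$. Put $Q(w,w')=\int_P(\nabla w\cdot\nabla w'-\pi^2ww')$ and $Q(w)=Q(w,w)$. By \eqref{eq:vol},
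\begin{equation}\label{eq:Qv}
Q(v)=\int_{\Sp}v(R)v'(R)R^2=-2\|\varphi\|^2+o(\|\varphi\|^2).
\end{equation}
Let $\tau=\lambda_1(P)-\pi^2\to0$. Normalize the first eigenfunction $u$ of $P$ so that $w=v-u$ is orthogonal to $v$ in $L^2(P)$. Then $\int_Pu^2\to2/\pi$. Since $Q(v,\zeta)=0$ for all $\zeta\in H_0^1(P)$,
\begin{equation}\label{eq:dir}
\tau\int_Pu^2=Q(w)-Q(v),\qquad Q(w,\zeta)=-\tau\int_Pu\zeta\quad(\zeta\in H^1_0(P)).
\end{equation}

Write $w=h+w_0$, with $h$ harmonic and $w_0\in H_0^1(P)$. The trace of $h$ is $v(R)$, so $\int_P|\nabla h|^2=(1+o(1))\eps^2$ and $\|h\|_{H^1}=O(\eps)$. The spectral gap of $B$, transplanted by $\Phi$, gives
\[
Q(w_0)\ge c\|w_0\|_{H^1}^2-C\Bigl(\int_Pw_0v\Bigr)^2,
\]
and here $\int_Pw_0v=-\int_Phv=O(\eps)$. Taking $\zeta=w_0$ in \eqref{eq:dir} gives $\|w_0\|_{H^1}\le C(\eps+\tau)$. The first identity in \eqref{eq:dir} then gives $\tau=O(\eps^2)$.

Along a subsequence, $w/\eps$ and $h/\eps$ therefore converge weakly in $H^1(B)$ to functions $w_\infty$ and $h_\infty$ with trace $-\varphi_\infty$. They satisfy $\Delta w_\infty+\pi^2w_\infty=0$ and $\Delta h_\infty=0$. Since $h$ and $w_0$ are orthogonal in energy, lower semicontinuity gives
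\[
\liminf\frac{Q(w)}{\eps^2}\ge1+\int_B|\nabla(w_\infty-h_\infty)|^2-\pi^2\int_Bw_\infty^2
=1-\D(\varphi_\infty)+\sum_{\ell\ge2}b_\ell\|\varphi_{\infty,\ell}\|^2 .
\]
Here $b_\ell$, for $\ell\ge1$, is the minimum of $\int_0^1\bigl(r^2y'^2+(\ell(\ell+1)-\pi^2r^2)y^2\bigr)dr$ subject to $y(1)=1$. It increases strictly with $\ell$. The minimizer for $\ell=1$ is $-v'$, so $b_1=v''(1)/v'(1)=-2$. With \eqref{eq:Qv} and \eqref{eq:dir}, this proves \eqref{eq:split} for $q(\varphi_\infty)=\sum_{\ell\ge2}(b_\ell+2)\|\varphi_{\infty,\ell}\|^2$. The proof of Proposition~\ref{prop:lower} is complete.

\section{Hexagonal competitors}\label{sec:upper}

\subsection{Construction}
Let $O_h$ be the symmetry group of the cube. Write
\[
I(P)=\frac{|\partial P|}{4\pi}\Bigl(\frac{|B|}{|P|}\Bigr)^{2/3}
\]
for the isoperimetric ratio.

\begin{prop}[Polyhedra modeled on the honeycomb]\label{prop:construct}
For large $N$ there are $O_h$-invariant $P_N\in\PP_N$ with $|P_N|=|B|$ such that
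\[
\|\varphi\|_\infty+\|\nabla\varphi\|_\infty^2\le\frac CN,\qquad
\eps^2=\frac{4\pi\gamma+o(1)}{N^{3/2}},\qquad
I(P_N)\le1+\frac{5\pi+o(1)}{9\sqrt3\,N}.
\]
\end{prop}

\begin{proof}
Fix a small $\eta>0$. Constants $C$ below are absolute, and $t>0$ is small depending on $\eta$.

Choose finitely many disjoint closed geodesic discs $V_i\subset\Sp$, permuted freely by $O_h$, that cover all but area $\eta$. Take them so small that equivariantly chosen normal coordinates $\chi_i$ distort distances by a factor at most $1+\eta$. Choose smooth cutoffs $0\le\zeta_i\le1$, supported in the interiors of the $V_i$, such that $\sum\zeta_i=1$ outside a set of area $2\eta$.

Let $X$ consist of the points of $\chi_i^{-1}(t\Gamma)$ in $V_i$, together with the $O_h$-orbit of a maximal $t$-separated subset of $\Sp\setminus\bigcup V_i$. Then
\[
\#X\le(1+C\eta)\frac{2\pi}{\sqrt3\,t^2},\qquad d:=\dist(\cdot,X)\le Ct .
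\]
On the support of $\zeta_i$ we have $d^2/2=(1+O(\eta))\,t^2\phi_0(\chi_i/t)$. The polyhedron $P=\{x:x\cdot\nu\le1\text{ for all }\nu\in X\}$ has radial function $R=1/\cos d$. Thus $R=1+d^2/2+O(t^4)$ and $|\nabla R|\le Ct$.

The mean of $\phi_0$ is $\frac5{18}$. Put
\[
f=t^2\sum_i\zeta_i\,\bigl(\phi_0(\chi_i/t)-\tfrac5{18}\bigr),\qquad \varrho=R-1-\tfrac5{18}t^2-f .
\]
Then $\|\varrho\|\le C\sqrt\eta\,t^2$ and $|\nabla\varrho|\le Ct$. Hence $\D(\varrho)\le\|\varrho\|\,\|\nabla\varrho\|\le C\sqrt\eta\,t^3$. Extend $f$ to $B$ as
\[
t^2\sum_i\zeta_i(\theta)\Bigl(u_0\Bigl(\frac{\chi_i(\theta)}t,\frac{1-r}t\Bigr)-\frac5{18}\Bigr),
\]
multiplied by a fixed cutoff equal to $1$ near $r=1$. The function $u_0-\frac5{18}$ is periodic, decays exponentially in $z$, and has energy $\ee$ per unit area. Derivatives of the cutoffs contribute $o(t^3)$. So $\D(f)\le(1+C\eta)4\pi\ee t^3$, and
\[
\D(R)\le(1+C\eta^{1/4})\,4\pi\ee\,t^3 .
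\]
Since $P$ is circumscribed about $B$, we have $|\partial P|=3|P|$. Therefore $I(P)=(|P|/|B|)^{1/3}\le1+(\frac5{18}+C\eta)t^2$.

Take $t^2=(1+C\eta)2\pi/(\sqrt3N)$, so that $\#X\le N$. Let $\eta\to0$ slowly as $N\to\infty$, and dilate by a factor $1+O(1/N)$ to restore the volume. This gives all the upper bounds. The lower bound for $\eps^2$ follows from \eqref{eq:Elower} and Lemma~\ref{lem:high}.
\end{proof}

\subsection{The deficits of the competitors}

\begin{prop}\label{prop:upper}
The polyhedra of Proposition~\ref{prop:construct} satisfy $\delta_\bullet(P_N)\le(c_\bullet+o(1))\eps^2/4\pi$ for each $\bullet\in\{\sigma,\mu,\lambda,T\}$.
\end{prop}

\begin{proof}
Note that $N^{-1}=o(\eps)$. For torsion, the claim is \eqref{eq:torsion}. For $\lambda_1$, use the trial function $v-h\in H_0^1(P)$ from Section~\ref{sec:DT}. It satisfies $Q(v-h)=Q(h)-Q(v)\le(1+o(1))\eps^2$ and $\int_P(v-h)^2\to2/\pi$, which gives the claim.

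For $\sigma_1$ and $\mu_1$ we use the notation of Section~\ref{sec:SN}. By symmetry, $U$ has mean zero.

\emph{The radial trial field.} We have $\widetilde\delta=O(N^{-2})$ and $\widetilde\Lambda=\Lambda_0+O(N^{-1})$. In the Steklov case this holds because $dS=(1+O(N^{-1}))d\theta$, so that $\int_{\partial P}(|x|^2-1)=O(N^{-2})$ by \eqref{eq:vol}. In the Neumann case it holds because $|P|=|B|$, so the integrals of a Lipschitz radial function over $P$ and over $B$ differ by $O(\|\varphi\|^2)$. By \eqref{eq:convert}, it remains to prove
\begin{equation}\label{eq:goal}
\mathcal Q(U,U)\le(1+o(1))g(1)^2\eps^2,\qquad\text{where }\mathcal Q(Y,Y')=\int_P\nabla Y\cdot\nabla Y'-\Lambda\langle Y,Y'\rangle .
\end{equation}

\emph{Multiplicity.} The eigenvalues and spectral subspaces of $P$ converge to those of $B$. So the span of the first three nonconstant eigenfunctions is $O_h$-invariant for large $N$. It converges to the first eigenspace of $B$, on which $O_h$ acts irreducibly. It is therefore irreducible for large $N$. Hence $\Lambda$ is a triple eigenvalue, uniformly separated from the next one.

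Let $Y$ be the component of $U$ orthogonal to this eigenspace. Then $\mathcal Q(U,\cdot)=\mathcal Q(Y,\cdot)$, and
\begin{equation}\label{eq:gap}
(\widetilde\Lambda-\Lambda)\langle U,U\rangle=\mathcal Q(U,U)=\mathcal Q(Y,Y)\asymp\|Y\|_{H^1}^2 .
\end{equation}
In particular $\|Y\|_{H^1}\to0$.

\emph{The residual.} Green's formula and \eqref{eq:normal} give, for every $V\in H^1(P;\R^3)$,
\begin{equation}\label{eq:residual}
\mathcal Q(U,V)=-\int_{\Sp}\nabla f\cdot V+O\bigl((N^{-1}+|\Lambda-\Lambda_0|)\|V\|_{H^1}\bigr).
\end{equation}
In the Steklov case we used $U\,dS=(1+O(N^{-1}))\theta\,d\theta$. In the Neumann case we used $g'(R)=O(N^{-1})$, and the fact that $\Delta U+\Lambda_0U$ is bounded and supported in the layer $P\setminus B$ of thickness $O(N^{-1})$.

The function $f$ is even, and the components of $\nabla f_\ell$ are sums of spherical harmonics of degrees $\ell\pm1$. The squared norm of $\nabla f$ dual to $\D^{1/2}$ is a rotation-invariant quadratic form in $f$, hence diagonal in $\ell$. For $\ell\ge2$ its multiplier is at most $\ell(\ell+1)/(\ell-1)\le\ell+4$. Since $\|f\|_\infty=O(N^{-1})$, we obtain from \eqref{eq:chain}
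\begin{equation}\label{eq:dual}
\Bigl|\int_{\Sp}\nabla f\cdot V\Bigr|\le(1+o(1))\,g(1)\,\eps\,\|\nabla V\|_{L^2(P)} .
\end{equation}
Taking $V=Y$ in \eqref{eq:residual} and using \eqref{eq:gap} gives $\|Y\|_{H^1}=O(\eps)$ and $\Lambda-\Lambda_0=o(\eps)$.

\emph{Conclusion.} For a fixed smooth $V$ on $\overline B$, integration by parts on $\Sp$ in \eqref{eq:residual} gives $\mathcal Q(Y,V)=o(\eps)$. Thus the components of any weak limit of $Y/\eps$ lie in the $\Lambda_0$-eigenspace of $B$. They are also orthogonal to it, so the limit is zero. By compactness, $\langle Y,Y\rangle=o(\eps^2)$. Now \eqref{eq:residual} and \eqref{eq:dual} give
\[
\|\nabla Y\|^2_{L^2(P)}+o(\eps^2)=\mathcal Q(U,Y)\le g(1)\,\eps\,\|\nabla Y\|_{L^2(P)}+o(\eps^2),
\]
which implies \eqref{eq:goal}.
\end{proof}

\section{Proof of the main theorems}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:construct} and~\ref{prop:upper} give one sequence with $\delta_\bullet\le(c_\bullet\gamma+o(1))N^{-3/2}$ for all four deficits. Conversely, choose $P_N\in\PP_N$ of volume $|B|$ whose deficit is within $N^{-2}$ of the infimum. Then $\delta_\bullet(P_N)\to0$, and Proposition~\ref{prop:lower} with \eqref{eq:Elower} gives the matching lower bound.
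\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
By Proposition~\ref{prop:lower}, after translation we have $P_N\to B$ and $\E(P_N)\le(4\pi\gamma+o(1))N^{-3/2}$. So the ratio of the two sides of \eqref{eq:honey}, applied to the faces, tends to $1$. Dilate the faces so that their total area is $2\sqrt3N$. Since $|\partial P_N|\to4\pi$, the dilation factor is $(1+o(1))(\sqrt3N/2\pi)^{1/2}$. The last assertion of Theorem~\ref{thm:honey} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:area}]
By definition,
\[
\sigma_1(P)\sqrt{|\partial P|/4\pi}=\bigl(1-\delta_\sigma(P)\bigr)I(P)^{-1/2}.
\]
The lower bound follows from Propositions~\ref{prop:construct} and~\ref{prop:upper}. For the upper bound, Fejes T\'oth's inequality \cite{FT48} states that every $P\in\PP_N$ satisfies
\[
\frac{|\partial P|^3}{|P|^2}\ge54(N-2)\tan\omega\,(4\sin^2\omega-1),\qquad\omega=\frac{\pi N}{6(N-2)} .
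\]
Expanding in $1/N$ gives $I(P)\ge1+\frac{5\pi}{9\sqrt3N}-O(N^{-2})$. Combine this with Theorem~\ref{thm:main}.
\end{proof}

\end{document}
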